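# Finite groups of symplectomorphisms of $\mathbb{CP}^2$ are linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite subgroup of $\mathrm{Symp}(\mathbb{CP}^2,\omega_{FS})$ is conjugate to a subgroup of $PU(3)$. In particular this answers a question of Weimin Chen. We also prove that finite symplectic actions on rational or ruled four-manifolds are algebraic up to deformation, with the possible exception of those that blow down to a del Pezzo surface of degree at most five with invariant rank one.

## 1. Introduction

All actions are smooth and effective.

**Theorem A.** *Every finite subgroup of $\mathrm{Symp}(\mathbb{CP}^2,\omega_{FS})$ is conjugate, by a symplectomorphism, to a subgroup of $PU(3)$. Two embeddings of a finite group in $PU(3)$ that are conjugate by a symplectomorphism are conjugate in $PU(3)$.*

In the next theorem, "rational or ruled" includes all blow-ups.

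**Theorem B.** *Let a finite group $G$ act symplectically on a closed rational or ruled four-manifold $(X,\omega)$. At least one of the following holds.*

1. *There is a $G$-invariant projective complex structure on $X$, and $\omega$ is joined to a Kähler form for it by a path of invariant symplectic forms.*
2. *The $G$-manifold $X$ is obtained by zero or more equivariant blow-ups from a monotone symplectic $G$-manifold $X_0\cong\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$ with $4\le k\le 8$ and $\operatorname{rank}H^2(X_0)^G=1$.*

*In particular, (1) holds if $X$ is irrational ruled, if $b_2(X)\le4$, or if $G$ does not embed in the Weyl group $W(E_8)$.*

We do not decide whether (1) also holds in case (2).

### Previous results

Wilczyński [W] and Hambleton–Lee [HL] proved that a finite group acting locally linearly and homologically trivially on $\mathbb{CP}^2$ is abstractly isomorphic to a subgroup of $PU(3)$. The action itself need not be linear [HLM].

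Chen [C1] proved symplectic linearity for cyclic groups and for metacyclic groups with a fixed point. He proved smooth linearity for symplectic actions with an isolated fixed point. He pointed out that these results all need a fixed point, and asked whether pseudofree symplectic actions of the groups $\mathbb Z_n\rtimes\mathbb Z_3$, which have none, are at least smoothly linear [C1, Question 2.2]. Lindsay and Zhang [LiZ] still list the finite symplectic symmetries of $\mathbb{CP}^2$ as incompletely understood. Theorem A answers Chen's question with symplectic conjugacy. It also covers every other group, including the Hessian, icosahedral, Klein and Valentiner groups.

Cyclic actions on $S^2$-bundles over $S^2$ were treated by Chen [C2] and Chiang–Kessler [CK]. For general finite groups, Chen–Li–Wu [CLW] and Lindsay–Zhang [LiZ] obtained invariant fibrations and restrictions on $G$. Theorem B produces an invariant complex structure. The involutions of [LiZ] that are not holomorphic for the product structure on $C\times\mathbb P^1$ are therefore holomorphic for another complex structure.

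### Method

We start from the idea of Chiang–Kessler [CK], which also appears in [C1] and builds on Gromov's work. For an invariant almost complex structure $J$, foliations by $J$-spheres are automatically invariant, and they put the action in a standard form.

Without a fixed point, $\mathbb{CP}^2$ has no invariant pencil of lines. We therefore look for foliations on a birational model of a *quotient*. (Resolutions of symplectic quotients were studied in [C3].) If there is an invariant triangle, such a model has two transverse rulings, as in [CK].

In the remaining cases it has one ruling, whose fibres carry four branch points. Their cross-ratio need not vary holomorphically. We show that its degree is extremal in Kneser's inequality, so it can be deformed to a covering, and this produces a complex structure. For linear actions these rulings come from classical invariant pencils, such as those of Hesse and Winger.

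## 2. Tools

An almost complex structure $J$ is *tame* if $\omega(v,Jv)>0$ for some symplectic form $\omega$ and all $v\ne0$. A *$k$-sphere* is an embedded $J$-holomorphic sphere of self-intersection $k$.

### Quoted results

**(L) Lines** [Gr]. If $\omega_{FS}$ tames $J$, two distinct points of $\mathbb{CP}^2$ lie on a unique $1$-sphere, called a line.

**(R) Rulings** [Gr, Mc, LZ, Z]. Suppose a closed tame four-manifold $X$ contains a $0$-sphere of class $F$. Then the connected $J$-curves of class $F$, counted with multiplicities, are the fibres of a map $\pi:X\to B$ onto a closed surface.

All but finitely many fibres are $0$-spheres, and these form a smooth bundle. The others are trees of negative spheres, each containing a $(-1)$-sphere. One has $b_2(X)=2+\sum(\text{number of components}-1)$, summed over the fibres.

If $J$ is integrable near a fibre, contracting $(-1)$-curves turns that fibre into a $0$-sphere, and $\pi$ is holomorphic near it. Conversely, a configuration that contracts holomorphically to a $0$-sphere is a fibre of a ruling.

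Rulings exist for every tame $J$ on an $S^2$-bundle over $S^2$ and on an irrational ruled manifold. In the latter case the ruling is unique.

**(E) Exceptional spheres** [Liu, P]. A closed symplectic four-manifold with $K\cdot[\omega]<0$ is rational or ruled. If it is rational and $b_2\ge3$, it has exceptional classes. Those of minimal area are represented by $(-1)$-spheres for every $\omega$-tame $J$.

**(G) Groups** [W, HL, Bl]. A finite subgroup of $\mathrm{Symp}(\mathbb{CP}^2)$ is isomorphic to a subgroup of $PU(3)$. By Blichfeldt's list, if it is nontrivial then either it has a nontrivial abelian normal subgroup or it is $A_5$, $PSL_2(7)$ or $A_6$.

**(M) Minimal models** [CLW]. Let $G$ act symplectically on $X=\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$, $k\ge2$, with no invariant disjoint union of symplectic $(-1)$-spheres. Then either some invariant compatible $J$ has a ruling with invariant fibre class, or $\operatorname{rank}H^2(X)^G=1$, $X$ is monotone and $3\le k\le8$. In the second case, if $k\geq 4$, then $G$ embeds in $W(E_8)$.

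### Deforming tame structures

A *$G$-surface* is a closed connected four-manifold $X$ with an action of a finite group $G$ and an invariant tame structure $J$. We also allow weighted blow-ups of these, regarded as orbifolds with isolated singular points. All choices below are equivariant.

**Definition.** Let $D\subset X$ be an invariant $J$-curve, possibly empty. The pair $(X,D)$ has *Kähler type* if $J$ is joined to an integrable structure by a smooth path of invariant tame structures for which $D$ is holomorphic.

Taming is open in $J$ and convex in $\omega$. Such a path is therefore tamed by a path of invariant symplectic forms, with arbitrarily prescribed invariant taming forms at its ends.

We use Gompf's interpolation [Go]. Suppose $\omega$ tames $J_0$ and $J_1$. Put $A=(1-\chi)J_0+\chi J_1$, where $0\le\chi\le1$ is a constant or a function. Then
$$J_\chi=A(-A^2)^{-1/2}=\frac1\pi\int_0^\infty\big((s-A)^{-1}-(s+A)^{-1}\big)\,ds \tag{1}$$
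is an almost complex structure. It is tamed by $\omega$, as one sees by substituting $v=(s\mp A)w$ in the two terms. It preserves every subspace that is complex for both $J_0$ and $J_1$, and it equals them where they agree. In particular, $C^0$-small changes of $J$ that keep $D$ holomorphic do not affect Kähler type.

The next lemma is the Thurston–Gompf argument [Go].

**Lemma 1.** *Let $\omega$ tame $J$, and let $I$ be another almost complex structure. Let $\eta$ be a closed form with $\eta(v,Jv)\ge0$ and $\eta(v,Iv)\ge0$ for all $v$. Suppose $\omega(v,Iv)>0$ whenever $v\neq0$ and $\eta(v,Iv)=0$. Then $\omega+C\eta$ tames both structures for large $C$.*

*Proof.* This follows from compactness of the unit tangent bundle. ∎

We can make $J$ integrable near a finite invariant set by interpolating to a constant structure in equivariant charts. Curves that are linear in these charts remain holomorphic. This applies to fixed curves and, with a suitable chart, to two transverse branches. The following extension to curves is an equivariant form of an observation of Sikorav [Si].

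**Lemma 2.** *Let $J$ be integrable near a closed invariant set $K$. Let $C$ be an invariant union of embedded $J$-curves, such that $C\cap K$ is finite and contains their mutual intersections. There are arbitrarily $C^0$-small invariant changes of $J$, trivial along $C$ and on a fixed neighbourhood of $K$, that make it integrable near $K\cup C$.*

*Proof.* For each component of $C$, choose holomorphic tubular neighbourhoods over small discs around its points in $K$. Extend them to a smooth tubular neighbourhood whose derivative is complex linear along the zero section. Extend also the holomorphic structure of the normal bundle, which is possible because every $\bar\partial$-operator over a curve is integrable. This gives an integrable structure near the component that equals $J$ along it and near $K$. Apply (1) with a cutoff supported in a thin neighbourhood. ∎

For coprime $a,b>0$, the weighted blow-up of $\mathbb C^2$ is the total space of $\mathcal O(-1)$ over the orbifold $E=\mathbb P(a,b)$. The blow-down map is $[u,v;t]\mapsto(t^au,t^bv)$. We blow up only where $J$ is integrable, in coordinates in which the stabilizer acts linearly, and diagonally if $a\ne b$.

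**Lemma 3.** *(a) A weighted blow-up of a tame manifold is tame.*

*(b) Let $f:X'\to X$ be a surjective pseudoholomorphic map onto a closed four-manifold, and a local diffeomorphism on a dense open set. Suppose both structures are integrable over an open set $U\subset X$ containing the critical values and the images of orbifold points. If $X'$ is closed and tame, then $X$ is tame.*

*Proof.* (a) Pull back a taming form. Add a small multiple of a curvature form of $\mathcal O(-E)$ that is supported near $E$ and positive definite along $E$.

(b) By Sullivan [Su], a closed almost complex manifold is tame exactly when it has no nonzero exact positive current of bidimension $(1,1)$. Suppose $\Theta$ is such a current on $X$.

Patch local plurisubharmonic potentials to get a function $u$, compactly supported in $U$, such that $\Theta-dd^cu$ is smooth near the critical values and the images of orbifold points. By Hodge theory, $\Theta-dd^cu=d\alpha$ with $\alpha$ smooth there. The exact current $df^*\alpha+dd^c(u\circ f)$ is locally the usual pullback of $\Theta$, so it is positive. Its pushforward is $(\deg f)\Theta\neq0$. Pairing it with a taming form on $X'$ gives a contradiction. ∎

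Consequently tameness survives contractions, finite quotients and resolutions with smooth end result, provided $J$ is integrable near the exceptional and non-free loci. Indeed, resolve the resulting meromorphic map by point blow-ups and apply Lemma 3.

**Lemma 4.** *Let $\hat X\to X$ be an equivariant weighted blow-up at finitely many points, with exceptional curve $E$. Let $D$ be an invariant $J$-curve that near each centre is empty or is the union of the two axes. Let $\hat D$ be its proper transform.*

*(a) If $(\hat X,E\cup\hat D)$ has Kähler type, so does $(X,D)$.*

*(b) If all weights are $(1,1)$ and $X$ has Kähler type, so does $\hat X$.*

*Proof.* (a) Let $J_t$ be the given path, with $J_0=J$. We make it constant near $E$, working with one component and its stabilizer. Mark the two axis points of $E$ if $a\ne b$ or if $D$ passes through the centre.

Since $H^1(E,TE(-\text{marked points}))=0$, the variation of $J_t|_{TE}$ is induced by invariant vector fields vanishing at the marked points. Their flow gives biholomorphisms $\psi_t:(E,J)\to(E,J_t)$.

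Choose $J_t$-complex complements to $TE$ that equal $T\hat D$ at $E\cap\hat D$. Parallel transport in $t$ extends $d\psi_t$ to complex bundle isomorphisms
$$A_t:(T\hat X|_E,J)\to(T\hat X|_E,J_t),\qquad A_0=\mathrm{id},$$
preserving $T\hat D$. Since $H^1(E,\mathcal O)=0$, we can multiply the normal component by $e^{th}$, for a suitable function $h$, so that $A_1$ induces a holomorphic isomorphism of normal bundles.

Next we linearize $J_1$ near $E$, by Grauert's method. Via $A_1$, the coordinates $x,y$ are sections of the $a$-th and $b$-th powers of the $J_1$-conormal bundle $\mathcal O(1)$. We have $E^2<0$ and $H^1(E,\mathcal O(k))=0$ for $k\ge0$. By the theorem on formal functions, $x$ and $y$ extend to $J_1$-holomorphic functions near $E$, vanishing along it to orders $a$ and $b$.

These functions can be chosen to vanish on the corresponding branches $\hat D_x,\hat D_y$ of $\hat D$. For this, apply the same argument to $\mathcal O(-aE-\hat D_x)$ and $\mathcal O(-bE-\hat D_y)$, which are trivial on $E$. After averaging, the functions identify a neighbourhood of $E$ equivariantly with the standard weighted blow-up.

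We thus have a $(J,J_1)$-biholomorphism $\phi$ near $E$ that preserves $\hat D$ and induces $A_1$ on $TE$ and on the normal bundle. Prolonging the path $A_t$ linearly, we may assume $A_1=d\phi|_E$.

By uniqueness of tubular neighbourhoods and isotopy extension, there is an equivariant isotopy $\Psi_t$ preserving $E$ and $\hat D$, with $d\Psi_t|_E=A_t$ and $\Psi_1=\phi$ near $E$. Then $\Psi_t^*J_t=J$ along $E$ for all $t$, and near $E$ for $t=0,1$. Use (1) in a thin neighbourhood to make the whole path equal to $J$ near $E$, without changing its ends. It now descends to $X$, where it is tame by Lemma 3.

(b) Argue in the same way with a centre $p$ in place of $E$. Choose equivariant isomorphisms $A_t:(T_pX,J)\to(T_pX,J_t)$, and realize $A_1$ by an equivariant biholomorphism of germs. An isotopy and a cutoff make the path constant near $p$. It then lifts to $\hat X$, where it is tame by Lemma 3. ∎

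**Lemma 5.** *Let $G\subset\mathrm{Symp}(\mathbb{CP}^2,\omega_{FS})$ be finite and let $J$ be invariant and $\omega_{FS}$-tame. If this $G$-surface has Kähler type, then $G$ is symplectically conjugate into $PU(3)$.*

*Proof.* The integrable structure $J_1$ has $c_1$ equal to three times a generator of $H^2$, and $c_1$ is positive on a taming form. Since $b_1=0$, it is Kähler. So it is a del Pezzo surface of degree nine, that is, $\mathbb P^2$. The group $G$ preserves a Fubini–Study form for $J_1$. Join that form to $\omega_{FS}$ by invariant symplectic forms, rescale them to be cohomologous, and apply Moser's argument equivariantly. ∎

## 3. Invariant rulings

Suppose a submersion $\pi$ to a surface has $J$-holomorphic fibres, and $\sigma$ is a positive area form on the base. Then $\pi^*\sigma(v,Jv)\ge0$, with equality exactly for vertical $v$. We use this repeatedly.

**Proposition 6.** *A $G$-surface with a ruling of invariant fibre class has Kähler type. If there are no reducible fibres and $E$ is an invariant $J$-holomorphic section, then $(X,E)$ has Kähler type.*

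*Proof.* The group permutes the fibres. By Lemma 2, make $J$ integrable near the reducible ones. Then $\pi$ is holomorphic near them. Extend the resulting local complex structures on $B$ to an invariant complex structure.

The smooth fibres form a bundle of Riemann spheres with structure group $PGL_2(\mathbb C)$. Choose an invariant connection that is compatible with the holomorphic structure near the reducible fibres. In the second case, choose it to make $E$ horizontal.

The connection and the complex structures of the base and fibres define an invariant structure $I$. It is integrable because the base is a curve, and it extends by $J$ over the reducible fibres. Apply Lemma 1 with $\eta=\pi^*\sigma$, and then (1). ∎

**Corollary 7.** *A finite subgroup of $\mathrm{Symp}(\mathbb{CP}^2)$ with a fixed point is conjugate into $PU(3)$.*

*Proof.* Blow up the point. The lines through it give an invariant ruling, with the exceptional curve as a section. Apply Proposition 6 and Lemmas 4 and 5. ∎

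By the Lefschetz theorem this includes Chen's result for cyclic groups. So a nontrivial element of finite order fixes either a point and a line, or exactly three points. Three such points are not collinear, since a line containing them would be fixed pointwise.

The next lemma is the construction of [CK].

**Lemma 8.** *Let $X$ be a $G$-surface with $b_2=2$ and two rulings $\pi_\pm:X\to B_\pm$ satisfying $F_+\cdot F_-=1$. Then $(\pi_+,\pi_-)$ is an equivariant diffeomorphism onto $B_+\times B_-$, where $G$ may exchange the factors. Choose an invariant complex structure and area form $\sigma$ on $B_+\sqcup B_-$. Then $\pi_+^*\sigma+\pi_-^*\sigma$ tames both $J$ and the product structure.*

*Proof.* The group permutes the classes $F_\pm$, and there are no reducible fibres. By positivity of intersections, fibres of different rulings meet once and transversally. The taming statement follows from the remark before Proposition 6. ∎

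## 4. Invariant hexagons

**Proposition 9.** *Let $X$ be a smooth $G$-surface with $b_1=0$ and $b_2=4$. Let $D=D_0\cup\dots\cup D_5$ be an invariant hexagon of $(-1)$-spheres. Suppose some element of $G$ rotates the hexagon by two steps. Then $(X,D)$ has Kähler type.*

*Proof.* Make $J$ integrable near $D$. The intersection matrix of the sides has rank four, so they span $H_2(X;\mathbb Q)$. Let $\Gamma\lhd G$ be the subgroup preserving every side, and put $H=G/\Gamma$.

**Step 1: the group $\Gamma$.** An element $1\neq\gamma\in\Gamma$ acts trivially on rational homology, so its fixed set has Euler characteristic six. The components meeting $D$ are sides and vertices, and they already contribute six. No $J$-curve is disjoint from $D$, so any other component would be a point. Hence $\Gamma$ acts freely off $D$.

Put $\zeta=e^{\pi i/3}$ and $L=\mathbb Z[\zeta]$. At the vertex $D_k\cap D_{k+1}$, let $\gamma$ act on the normal lines of $D_k$ and $D_{k+1}$ by $e^{2\pi i\alpha}$ and $e^{2\pi i\beta}$. Assign to it the element
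$$\alpha\zeta^k+\beta\zeta^{k+1}\in\mathbb C/L.$$
Since $D_{k+1}^2=-1$, the corresponding pair at the next vertex is $(\alpha+\beta,-\alpha)$. Since $\zeta^k+\zeta^{k+2}=\zeta^{k+1}$, the assigned element is independent of $k$.

This identifies $\Gamma$ with $L'/L$, for a lattice $L'$ invariant under $H$ acting by symmetries of the regular hexagon. In particular $\zeta^2L'=L'$. The ring $\mathbb Z[\zeta^2]=L$ is a principal ideal domain, so $L'=cL$ for some $c\in\mathbb C^*$. The group $H$ permutes the six shortest vectors $c\zeta^k$.

**Step 2: a model of the quotient.** If the rays through the $c\zeta^k$ are the rays through the $\zeta^k$, put $X_1=X$ and $W=X/\Gamma$.

Otherwise each cone $\langle\zeta^k,\zeta^{k+1}\rangle$ contains exactly one new ray. Let $X_1\to X$ be the corresponding weighted blow-up of the six vertices. The minimal resolution of $X_1/\Gamma$ contains a cycle of spheres lying over $D$. Their self-intersections are determined by $D_k^2=-1$ and the local actions at the vertices. They therefore agree with those of the resolved toric surface defined by our twelve rays in $L'$.

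That toric surface contracts, by successive contractions of boundary $(-1)$-curves, to the surface with rays $c\zeta^k$. Perform the same contractions here, and call the result $W$.

In both cases $W$ is a smooth $H$-surface, by Lemma 3. It has $b_1=0$, $b_2=4$ and a hexagon $D'$ of $(-1)$-spheres, on whose sides $H$ acts faithfully.

Let $r\in H$ be a rotation of order three. Its trace on $H^2(W)$, computed from the sides, is $1$. It fixes no point of $D'$, hence no curve. So it has exactly three fixed points. The $2$-group $H/\langle r\rangle$ fixes one of them. Thus $H$ fixes a point $p\in W\setminus D'$.

**Step 3: two rulings.** Make $J$ integrable near $p$. This change and the next are small and supported away from $D'$, so they lift to $X$.

For $k=0,1,2$, the chains $D'_k+D'_{k+1}$ and $D'_{k+3}+D'_{k+4}$ are fibres of a ruling. It has no other reducible fibre, since $b_2=4$. Let $C_k$ be its fibre through $p$. This is a $0$-sphere meeting the opposite sides $D'_{k-1}$ and $D'_{k+2}$. The three curves $C_k$ meet pairwise transversally, and only at $p$.

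Make $J$ integrable near them, blow up $p$, and contract their proper transforms. We obtain an $H$-surface $Q$ with $b_2=2$. The six sides become $0$-spheres. Sides of equal parity are disjoint, and sides of opposite parity meet once, giving nine nodes. The exceptional curve over $p$ becomes an invariant sphere $\Delta$ meeting each side once.

Thus the even and odd sides are fibres of two rulings $\pi_\pm$, with common section $\Delta$. Lemma 8 identifies $Q$ with $\Delta\times\Delta$. Let $I$ be the product structure defined by $J|_\Delta$. By (R), $\pi_+$ is $J$-holomorphic near the even sides and $\pi_-$ is $J$-holomorphic near the odd sides. Hence $I=J$ near the nine nodes.

**Step 4: lifting.** Let $\hat X$ be the blow-up of $X_1$ at the points over $p$, and let $f:\hat X\to Q$ be the induced map. Over a neighbourhood of the nodes, lift $I$ as $J$.

Away from the nodes, $f$ is a covering branched only along the sides. Near a ramification curve over an even side, we have $\pi_+f=w^k$ for a $J$-holomorphic defining function $w$. The pair $(w,\pi_-f)$ is a smooth chart, in which the lift of $I$ is the standard structure. The same holds for odd sides. So $I$ lifts to an invariant integrable structure $\hat I$ on $\hat X$. All exceptional curves of $\hat X\to X$ and the proper transform of $D$ are $\hat I$-holomorphic.

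Put $\eta=f^*(\pi_+^*\sigma+\pi_-^*\sigma)$. It is semipositive for both structures, and $\eta(v,\hat Iv)=0$ only if $df(v)=0$. For such $v$ we have $\hat Iv=Jv$. This is clear over the nodes. Along a ramification curve, $\ker df$ is complex for both structures, and $dw$ restricts to it as an isomorphism that is complex linear for both.

Lemma 1, formula (1) and Lemma 4(a) finish the proof. ∎

**Corollary 10.** *Let $G\subset\mathrm{Symp}(\mathbb{CP}^2)$ be finite and let $J$ be invariant and $\omega_{FS}$-tame. If $G$ preserves a set of three non-collinear points, then it is conjugate into $PU(3)$.*

*Proof.* If $G$ is not transitive on the points, use Corollary 7. Otherwise blow them up. The exceptional curves and the sides of the triangle form a hexagon as in Proposition 9. Apply Lemmas 4 and 5. ∎

## 5. Four groups generated by involutions

Write $N_{18}=\mathbb Z_3^2\rtimes\{\pm1\}$, and $\mathrm{Dih}_n$ for the dihedral group of order $2n$.

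**Proposition 11.** *If a finite group $G\subset\mathrm{Symp}(\mathbb{CP}^2)$ has a normal subgroup $N\cong N_{18}$, or if $G=N$ is $A_5$, $PSL_2(7)$ or $A_6$, then $G$ is conjugate into $PU(3)$.*

Write $X=\mathbb{CP}^2$ and choose an invariant compatible $J$. Each of the $m$ involutions of $N$ fixes a line, its *mirror*. Make $J$ integrable near the mirrors and all other non-free points of $N$.

Let $Z$ be the minimal resolution of $X/N$, with exceptional curves $E_i$. It is tame by Lemma 3. Let $T\subset Z$ be the proper transform of the image of the mirrors. Small $G/N$-invariant changes of $J$ on $Z$, supported away from $T\cup\bigcup E_i$, lift to $X$.

We shall establish the following table. Here $[b_1,\dots,b_r]$ denotes a chain with self-intersections $-b_i$. The underlined curve is called $S$. An entry $n$ in the fourth column denotes a singular point $y^2=x^n$ of $T$.

| $N$ | $m$ | exceptional chains | singularities of $T$ | types of reducible fibres |
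|---|---|---|---|---|
| $N_{18}$ | 9 | $[\underline2]$ | $3,3,3,3$ | none |
| $A_5$ | 15 | $[2,2],\ [3,\underline2]$ | $2,3,5$ | $3$ |
| $PSL_2(7)$ | 21 | $[2],\ [2,2],\ [3,\underline2,2]$ | $3,4$ | $2,3$ |
| $A_6$ | 45 | $[2],\ [\underline3,2]$ | $3,3,4,5$ | $2$ |

### Step 1: isotropy

We use the following standard facts about these groups. All involutions are conjugate. Every subgroup is cyclic, is dihedral, or contains $A_4$, $\mathbb Z_7\rtimes\mathbb Z_3$ or $\mathbb Z_3^2$. The conjugacy classes of cyclic subgroups of order at least three, with their normalizers, are:

- in $N_{18}$: four classes $\mathbb Z_3\subset N_{18}$;
- in $A_5$: $\mathbb Z_3\subset\mathrm{Dih}_3$ and $\mathbb Z_5\subset\mathrm{Dih}_5$;
- in $PSL_2(7)$: $\mathbb Z_3\subset\mathrm{Dih}_3$, $\mathbb Z_4\subset\mathrm{Dih}_4$ and $\mathbb Z_7\subset\mathbb Z_7\rtimes\mathbb Z_3$;
- in $A_6$: two classes $\mathbb Z_3\subset N_{18}$, and $\mathbb Z_4\subset\mathrm{Dih}_4$, $\mathbb Z_5\subset\mathrm{Dih}_5$.

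The centralizer of an involution is $\mathbb Z_2$, $\mathrm{Dih}_2$, $\mathrm{Dih}_4$, $\mathrm{Dih}_4$, respectively.

An element $g$ of order at least three has exactly three fixed points. Otherwise its normalizer would fix its unique isolated fixed point. There $g$ acts as a scalar, so $g$ would be central in its normalizer, which it is not.

Point stabilizers embed in $U(2)$. This excludes $A_4$ and $\mathbb Z_7\rtimes\mathbb Z_3$. It also excludes $\mathbb Z_3^2$, which would contain a reflection of order three. So all stabilizers are cyclic or dihedral.

A stabilizer $\mathrm{Dih}_n$ acts as a reflection group. Its quotient is smooth, and the mirrors map to the curve $y^2=x^n$.

Now let the normalizer of $\langle g\rangle$ act on the three fixed points of $g$.

- If the normalizer is $\mathrm{Dih}_n$, it fixes one point, where $g$ has weights $(1,-1)$. It exchanges the two eigenlines there, and hence the other two points. By linearity of $g$, these have type $\frac1n(1,2)$.
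- If it is $N_{18}$, it is transitive, with stabilizer $\mathrm{Dih}_3$.
- If it is $\mathbb Z_7\rtimes\mathbb Z_3$, it is transitive. Up to affine transformations of $\mathbb F_7$, the three exponents of $g$ are $\{0,1,-1\}$ or $\{0,1,3\}$. In the first case $dg$ has determinant one at exactly one fixed point, contradicting transitivity. So the type is $\frac17(1,3)$.

The types $\frac13(1,2)$, $\frac14(1,2)$, $\frac15(1,2)$, $\frac17(1,3)$ give the chains $[2,2]$, $[2]$, $[3,2]$, $[3,2,2]$. Among these, only the points of type $\frac14(1,2)$ lie on a mirror, and $T$ meets the corresponding $(-2)$-curve once, transversally.

Finally, the stabilizer of the isolated fixed point of an involution is its centralizer. This supplies the chain $[2]$ for $N_{18}$, disjoint from $T$, and the entry $n=2$ for $A_5$. Every point fixed by a $\mathrm{Dih}_2$ is such an isolated fixed point, so the list is complete.

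This proves the first four columns. Since the mirrors are conjugate, $T$ is irreducible, and its normalization is a sphere.

### Step 2: a ruling of $Z$

By transfer, $b_1(Z)=0$ and $H^2(Z;\mathbb Q)$ has basis $h,E_i$, where $h$ comes from the class on $X/N$ that pulls back to a line. We have
$$h^2=\frac1{|N|},\qquad h\cdot E_i=0,\qquad K_Z=-(m+3)h-\sum c_iE_i,\quad c_i\ge0.$$
The last formula follows from the ramification formula and minimality of the resolution. The image of a general line is a $J$-curve of class $|N|h$. Hence $K_Z$ is negative on every taming form, and $Z$ is rational by (E).

If $N=N_{18}$, then $b_2(Z)=2$. So $Z$ has a ruling, and the $(-2)$-sphere $S$ is a section.

In the other cases $Z$ contains a $(-1)$-sphere, by (E). Let $e$ be any such sphere. Put $a_i=e\cdot E_i\ge0$, $M=-(E_i\cdot E_j)$, and $d=|N|\,h\cdot e$, a positive integer. The equations $e^2=K_Z\cdot e=-1$ give
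$$a^{T}M^{-1}a=1+\frac{d^2}{|N|},\qquad d\le\frac{|N|}{m+3}. \tag{2}$$
Thus $d\le3,7,7$ for $A_5$, $PSL_2(7)$, $A_6$, and $a^TM^{-1}a\le31/24$. The blocks of $M^{-1}$ are
$$\frac12,\qquad\frac13\begin{pmatrix}2&1\\1&2\end{pmatrix},\qquad\frac15\begin{pmatrix}2&1\\1&3\end{pmatrix},\qquad\frac17\begin{pmatrix}3&2&1\\2&6&3\\1&3&5\end{pmatrix}.$$
A chain met at least twice contributes at least $7/5>31/24$. So the left side of (2) is a sum of diagonal entries, at most one from each block. The only solutions are:

- for $A_5$: $\frac23+\frac25$, with $d=2$;
- for $PSL_2(7)$: $\frac23+\frac37$ with $d=4$, and $\frac12+\frac57$ with $d=6$;
- for $A_6$: $\frac12+\frac35$, with $d=6$.

Therefore $e$ and some of the $E_i$ form one of two chains:

- *type 2:* $[2,1,2]$, with multiplicities $1,2,1$;
- *type 3:* $[3,1,2,2]$, with multiplicities $1,3,2,1$.

Make $J$ integrable near $e$. The chain contracts to a $0$-sphere, so it is a fibre of a ruling $\pi:Z\to B$. The curve $S$ is a section. Every other $E_i$ lies in the chain or is disjoint from it, and so is vertical.

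Every reducible fibre contains a $(-1)$-sphere, and hence is one of these chains. For $A_5$ and $A_6$ the first chain uses all the vertical $E_i$. For $PSL_2(7)$ the remaining ones lie in exactly one more fibre, of the other type. Make $J$ integrable near that fibre too. This proves the last column of the table.

In all four cases the fibre class $F$ satisfies $F^2=0$, $F\cdot S=1$, and $F\cdot E_i=0$ for $E_i\ne S$. So $d_F=|N|\,h\cdot F$ satisfies $d_F^2=|N|(M^{-1})_{SS}$, which gives $d_F=3,6,12,12$. These intersection numbers determine $F$, so the ruling is $G$-invariant.

The class of $T$ is $2mh$ modulo vertical curves. Hence in every case
$$T\cdot F=\frac{2m\,d_F}{|N|}=3,\qquad T\cap S=\varnothing .$$

### Step 3: the position of $T$

By positivity of intersections, $\pi$ maps the normalization of $T$ openly and discretely to $B\cong S^2$. This map is therefore topologically a branched covering, and its local degrees are local intersection numbers with fibres. By Riemann–Hurwitz its total ramification is four.

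Each singular point with odd $n$ contributes at least one. In a reducible fibre, $T\cdot F=3$ forces $T\cdot e=1$. So a fibre of type 3 contributes two. A fibre of type 2 contributes at least one, with equality exactly when $T$ avoids its nodes. Neither contains a singular point of $T$.

In each row of the table these lower bounds add up to four. Consequently:

- $T$ avoids the nodes of the reducible fibres;
- the fibre through a singular point of $T$ meets $T$ there with multiplicity exactly two, and transversally at one other point;
- all other smooth fibres meet $T$ transversally in three points.

Let $P\subset B$ be the set of images of the singular points of $T$. Make $J$ integrable near the fibres over $P$. They remain fibres, and Steps 2 and 3 apply to the new $J$.

Let $O$ be the orbifold $B\setminus P$, with a cone point of order $k$ for each fibre of type $k$. Its Euler characteristic in the four cases is $-2,-\frac53,-\frac76,-\frac52$. The sums of the entries $n$ are $12,10,7,15$. Thus in every case
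$$\chi(O)=-\frac16\sum n. \tag{3}$$

### Step 4: a family of four-point covers

Let $\bar Z$ be obtained from $Z$ by contracting the vertical $E_i$. Then $\bar Z=\hat X/N$, where $\hat X\to X$ is the weighted blow-up defined by the toric ray of $S$. In the coordinates of Step 1, its weights are $(1,1)$, $(3,1)$, $(3,2)$, $(1,2)$ in the four cases. Call its exceptional curve $E$.

A fibre of type $k$ is obtained from a smooth fibre by blowing up one point and then nodes, so its germ is unique. Near this fibre, $\bar Z$ is therefore
$$(\mathbb D\times\mathbb P^1)/\mu_k,\qquad \xi(s,z)=(\xi s,\xi z),\qquad\pi=s^k .$$
By Step 3, the preimage of $S\cup T$ meets $\{s=0\}$ in four distinct points. These are one fixed point on $S$, the $k$ points over $T\cap e$, and, if $k=2$, the other fixed point. The preimage has degree four over $\mathbb D$, so near $s=0$ it consists of four disjoint sections.

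Pull $\bar Z$ and $\hat X$ back to the universal orbifold cover $\tilde O$, normalizing over the cone points. The first pullback is a smooth bundle of Riemann spheres with four disjoint sections. The second, $\mathcal C$, is an $N$-cover of it, branched exactly along these sections. Hence $\mathcal C\to\tilde O$ is a smooth bundle of $J$-curves.

Nontrivial elements of $\pi_1^{orb}(O)$ have only isolated fixed points on $\mathcal C$. So $\mathcal C$ is an orbifold covering of the part of $\hat X$ over $O$.

Let $\Lambda$ be the group of pairs consisting of an element of $G$ and a lift to $\tilde O$ of its action on $O$. It acts on $\mathcal C$. It acts on $\tilde O$ with finite kernel, through a group $\bar\Lambda$ that contains $\pi_1^{orb}(O)$ with finite index.

Let $\lambda:\mathbb H\to\mathbb H/\Gamma(2)=\mathbb C\setminus\{0,1\}$ be the modular function. Normalize three sections to be $0,1,\infty$. This identifies $\mathcal C/N$ with $\tilde O\times\mathbb P^1$, and the fourth section becomes $\lambda\circ\tau$ for a smooth map
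$$\tau:\tilde O\to\mathbb H .$$
The $j$-invariant $j\circ\tau$ of the four points descends to $B\setminus P$, and it is holomorphic near $P$.

At a point of $P$ with label $n$ and local coordinate $t$, exactly two of the four points collide. By Step 3, their difference satisfies $(z_1-z_2)^2=t^n\cdot(\text{unit})$. So $j\circ\tau$ has a pole of order $n$ there, and
$$\deg(j\circ\tau)=\sum n. \tag{4}$$

Elements of $\Lambda$ permute the sections and act holomorphically between fibres. Hence $\tau\circ\gamma=\rho(\gamma)\circ\tau$ for some $\rho(\gamma)\in PSL_2(\mathbb Z)$. The image of $\tau$ has interior, so $\rho(\gamma)$ is unique. We obtain a homomorphism $\rho:\bar\Lambda\to PSL_2(\mathbb Z)$.

### Step 5: straightening $\tau$

*Claim.* There is a $\rho$-equivariant orientation-preserving diffeomorphism $\tau':\tilde O\to\mathbb H$ that equals $\tau$ over a punctured neighbourhood of $P$.

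Choose a torsion-free subgroup $\Lambda_0\subset\pi_1^{orb}(O)\cap\rho^{-1}(\Gamma(2))$ of finite index, and put $\Sigma=\tilde O/\Lambda_0$. Then $\tau$ induces a proper map $f:\Sigma\to\mathbb H/\Gamma(2)$, holomorphic near the punctures. The group $\Gamma(2)$ has index six in $PSL_2(\mathbb Z)$, so (3) and (4) give
$$\deg f=-\chi(\Sigma).$$

Remove small cusp neighbourhoods and their preimages, and double. We obtain a map of closed oriented surfaces $\Sigma_1\to\Sigma_2$ of degree $\deg f$, with $\chi(\Sigma_1)=(\deg f)\chi(\Sigma_2)$.

By Edmonds [Ed], a map of nonzero degree between closed oriented surfaces is homotopic to a pinch followed by a branched covering. The equality of Euler characteristics leaves no room for pinched handles or branch points. So the doubled map is homotopic to a covering. Since $\pi_1\Sigma$ injects into $\pi_1\Sigma_1$, the map $f$ is injective on $\pi_1$.

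The lift $f':\Sigma\to\Sigma'=\mathbb H/\rho(\Lambda_0)$ is thus a proper map and a homotopy equivalence. The covering $\Sigma'\to\mathbb H/\Gamma(2)$ is finite because $\deg f\ne0$. Its degree is $-\chi(\Sigma')=\deg f$. Hence $f'$ has degree one. Being holomorphic near the punctures, it matches them bijectively and is biholomorphic near each.

Uniformize $O$ using an invariant conformal structure on $B$, so that $\bar\Lambda$ becomes a Fuchsian lattice. The kernel of $\rho$ is finite and normal, hence trivial. By the previous paragraph, $\rho$ is an isomorphism onto a lattice and preserves parabolic elements in both directions.

The Fenchel–Nielsen theorem says that such an isomorphism is induced by an equivariant diffeomorphism $\tau'$ (see [Ma]). It preserves orientation, since $f'$ preserves the orientation of peripheral loops.

At each cusp of $\tilde O/\bar\Lambda$, the maps $\tau$ and $\tau'$ give two collars of the same cusp of $\mathbb H/\rho(\bar\Lambda)$. By uniqueness of collars, we can change $\tau'$ there so that the collars agree near the puncture. A power of the Dehn twist about the cusp then makes their lifts agree. This proves the claim.

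### Step 6: the complex structure

An element $\gamma\in\Lambda$ acts on $\tilde O\times\mathbb P^1$ by
$$(b,z)\mapsto\big(\gamma b,\ M_\gamma(\tau(b))z\big).$$
Here $M_\gamma(w)$ is the Möbius map that renormalizes the permuted points $0,1,\infty,\lambda(w)$. It is holomorphic in $w\in\mathbb H$. So $(w,z)\mapsto(\rho(\gamma)w,M_\gamma(w)z)$ defines a holomorphic action on $\mathbb H\times\mathbb P^1$ preserving the four sections.

The map $\tau\times\mathrm{id}$ is equivariant. It is a homotopy equivalence between the complements of the sections, because both bases are contractible. Hence our $N$-cover, together with its $\Lambda$-action, is pulled back from a cover of the second complement.

Complete that cover to a branched cover $\mathcal U\to\mathbb H\times\mathbb P^1$. Then $\mathcal U\to\mathbb H$ is a proper holomorphic submersion with a holomorphic $\Lambda$-action, and $\mathcal C\cong\tau^*\mathcal U$. This isomorphism is smooth along the ramification curves too. Indeed, near such a curve each covering has the form $u\mapsto u^k\cdot(\text{smooth unit})$ in a fibrewise holomorphic coordinate $u$, and we can take $k$-th roots.

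By Step 5, $\Lambda$ acts properly on $\mathcal U$. Choose an invariant Ehresmann connection on $\mathcal U\to\mathbb H$ tangent to the ramification curves. Define $\Phi:\mathcal C\to\mathcal U$ on the fibre over $b$ as the composite
$$\mathcal C_b\cong\mathcal U_{\tau(b)}\longrightarrow\mathcal U_{\tau'(b)},$$
where the arrow is parallel transport along the hyperbolic geodesic. This is an equivariant diffeomorphism.

Pull back the complex structure of $\mathcal U$ by $\Phi$. It descends to a $G$-invariant integrable structure $I$ on the part of $\hat X$ over $O$.

Near $P$ we have $\tau'=\tau$, and $J$, $\pi$ and the four sections are holomorphic. So $\Phi$ is $J$-holomorphic there, and $I$ extends by $J$ to all of $\hat X$. The curve $E$ is the ramification curve over $S$, so it is $I$-holomorphic.

Let $\eta$ be the pullback to $\hat X$ of an area form on $B$, smooth in the orbifold sense at the cone points. Over $O$, the fibres are holomorphic for both $I$ and $J$, with the same orientations of fibre and base. Near the fibres over $P$ we have $I=J$. So Lemma 1 applies, and $(\hat X,E)$ has Kähler type by (1). Lemmas 4 and 5 complete the proof of Proposition 11. ∎

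## 6. Proofs of the theorems

### Proof of Theorem A

Write $X=\mathbb{CP}^2$ and choose an invariant compatible $J$. By (G) and Proposition 11, we may assume that $G$ has a nontrivial elementary abelian normal subgroup $A$.

Suppose $A$ has a fixed point. By Corollary 7 it is conjugate to a diagonal group. So its fixed set, which $G$ preserves, is a point and a line, or three non-collinear points. Apply Corollary 7 or Corollary 10.

Suppose $A$ has no fixed point. Then every $1\ne g\in A$ has exactly three fixed points, and $A$ permutes them transitively. The stabilizer of one of them acts freely on the unit tangent sphere, so it is cyclic. Hence $A=\langle g,g'\rangle\cong\mathbb Z_3^2$.

We claim that $A$ is its own centralizer. An element $c$ centralizing $A$ acts on $X^g$ as a power of $g'$, and on $X^{g'}$ as a power of $g$. After multiplication by an element of $A$, it fixes all six points. If it were then nontrivial, its fixed set would be a point and a line, and $A$ would fix the point. This proves the claim, and so $G/A\subset GL_2(\mathbb F_3)$.

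If $G/A$ preserves a line $\langle g\rangle\subset A$, then $G$ preserves $X^g$, and Corollary 10 applies.

Otherwise $-1\in G/A$. Indeed, $-1$ is the only involution of $SL_2(\mathbb F_3)$. A subgroup of $GL_2(\mathbb F_3)$ avoiding it therefore has order at most two or has a normal subgroup of order three, and in either case it preserves a line. The preimage of $\{\pm1\}$ is then a normal subgroup $N_{18}$, and Proposition 11 applies. This proves the first statement.

For the second, lift the conjugating symplectomorphism to a connection-preserving automorphism of $\mathcal O(1)$. It identifies the preimages in $U(3)$ of the two copies of $G$, and it is the identity on scalars. The equivariant index of the Dolbeault–Dirac operator with coefficients in $\mathcal O(1)$ does not depend on the invariant compatible almost complex structure. For a linear action this index is the representation $H^0(\mathbb P^2,\mathcal O(1))$. So the two three-dimensional unitary representations are equivalent. ∎

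### Proof of Theorem B

Choose an invariant compatible $J$. Kähler type implies (1). Indeed, a compact complex surface with even $b_1$ is Kähler, it is projective if $b^+=1$, and a Kähler form can be averaged.

If $X$ is irrational ruled, its ruling is unique and hence invariant. Apply Proposition 6.

Let $X$ be rational. If it contains an invariant disjoint union of symplectic $(-1)$-spheres, choose $J$ to make them holomorphic. Make $J$ integrable near them and contract them. By Lemma 3 the result is again a rational $G$-surface. By Lemma 4(b) and induction on $b_2$, it suffices to treat the case where no such union exists.

For $\mathbb{CP}^2$ use Theorem A, together with the Gromov–Taubes theorem that every symplectic form on it is standard up to scale and diffeomorphism.

For an $S^2$-bundle with homologically trivial action, use Proposition 6. If the action on homology is nontrivial, the manifold is $S^2\times S^2$ and $G$ exchanges its two rulings. Then use Lemma 8.

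In the remaining cases apply (M). An invariant ruling is covered by Proposition 6. Invariant rank one with $4\le k\le8$ is alternative (2).

If the invariant rank is one and $k=3$, the six exceptional classes have equal area. By (E) they are represented by an invariant hexagon of $(-1)$-spheres. If $G$ acted on its sides through a $2$-group, it would preserve a pair of opposite sides. Their sum would be an invariant class of square $-2$, which is impossible because the invariant classes are multiples of $K$ and $K^2=6$. So some element rotates the hexagon by two steps, and Proposition 9 applies.

Finally, in case (2) the manifold $X$ is rational, $b_2(X)\ge5$, and $G$ embeds in $W(E_8)$ by (M). This gives the last assertion. ∎
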